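\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}

\def\AA{{\mathbb A}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\bP{{\mathbf P}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cH{{\mathcal H}}
\def\cO{{\mathcal O}}
\def\cU{{\mathcal U}}
\def\cY{{\mathcal Y}}
\def\tY{{\widetilde Y}}
\def\ac{{\overline{\rm ac}}}
\def\llp{\mathopen{(\!(}}
\def\rrp{\mathclose{)\!)}}
\def\llb{\mathopen{[\![}}
\def\rrb{\mathclose{]\!]}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ev}{\operatorname{ev}}

\newtheorem*{thmblock}{Theorem}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{question}[subsubsection]{Question}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
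\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title[Points of bounded height over $\CC\llp t\rrp$]{The Batyrev-Manin exponent and periodicity for points of bounded height over $\CC\llp t\rrp$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an algebraic variety, or more generally a subanalytic set, over $\CC\llp t\rrp$. We prove that the dimension of the set of polynomial points of degree less than $r$ on $X$ is, for large $r$, the sum of a linear and a periodic function of $r$, and we identify the slope as a logarithmic Fujita invariant. The same holds for points with coordinates in $\CC(t)$, with the usual Fujita invariant. This establishes the geometric analogue of the Batyrev-Manin conjecture on the growth exponent, for integral points on all affine varieties and for rational points on all projective varieties over $\CC(t)$. Along the way we show that a positive Fujita invariant is computed by a free rational curve whose degree depends only on that invariant and on the dimension.
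\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Over $\CC(t)$, the points of bounded height on a variety form a complex algebraic variety, whose dimension plays the role of the logarithm of the counting function. Cluckers, Comte and Loeser proved in \cite{CCL} that, on an irreducible affine variety of dimension $m$ and degree $d$, the polynomial points of degree $<r$ form a set of dimension at most $r(m-1)+\lceil r/d\rceil$. This is a geometric version of the bounds originating with Bombieri and Pila \cite{BP}. Since then, Buggenhout, Hendel and Vermeulen \cite{BHV} have proved the geometric dimension growth conjecture, and Binyamini, Cluckers and Novikov \cite{BCN} have shown that the transcendental part of a subanalytic set has finitely many polynomial points of each degree.

Bounds in terms of $m$ and $d$ alone are far from the truth for most varieties. Over number fields, the correct exponent is predicted by the conjecture of Batyrev and Manin \cite{BM} and by its logarithmic variant for integral points, see \cite{CLT}. Over $\CC(t)$ it has been computed for special classes of varieties, for instance for compactifications of vector groups by Chambert-Loir and Loeser \cite{CLL} and for smooth hypersurfaces of low degree by Browning and Vishe \cite{BV}. For Fano varieties and Fano fibrations, Lehmann, Riedl and Tanimoto \cite{LT}, \cite{LRT} have shown that families of unexpectedly large dimension are accounted for by Fujita invariants.

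In this paper we determine the exponent for every variety and every subanalytic set. We prove in fact that the difference between the dimension and its linear part is eventually periodic. This may be viewed as a counterpart, for the global problem of counting by height, of the rationality theorems for Poincar\'e series of definable sets which begin with Denef \cite{De84}.

\subsection{}\label{ss:statements}
Let us state the main results. Put $K=\CC\llp t\rrp$, $\cO_K=\CC\llb t\rrb$ and $F=\CC(t)$. Throughout the paper $R$ denotes either $\CC[t]$ (the \emph{integral case}) or $\CC(t)$ (the \emph{rational case}). We treat both cases together and omit $R$ from the notation.

Write $x\in R^n$ as $(p_1/q,\dots,p_n/q)$, with $q,p_1,\dots,p_n$ coprime polynomials. The height of $x$ is the largest of their degrees. For $X\subset K^n$, let $n_r(X)$ be the dimension of the set of points of $X\cap R^n$ of height $<r$, see Definition \ref{def:family}. In the integral case this is the function studied in \cite{CCL}. By a subanalytic set we mean a set definable in the analytic Denef-Pas language of \cite[\S 3.2]{CCL}. For example, any set given by polynomial equations, inequations and congruences modulo powers of $t$ is subanalytic. The following statement is part of Theorem \ref{main}.

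\begin{thmblock}
Let $X\subset K^n$ be a subanalytic set of dimension $m$ which meets $R^n$. There exist a rational number $\alpha=\alpha(X)\geq 0$ and an integer $N\geq 1$, the latter depending only on $m$ and $\alpha$, such that
\begin{align*}
n_r(X)&\leq \alpha(r-1)+m &&\text{for all } r\geq 1,\\
n_{r+N}(X)&=n_r(X)+\alpha N &&\text{for all large } r.
\end{align*}
\end{thmblock}

In particular $n_r(X)=\alpha r+O(1)$, and the series $\sum_{r\geq r_0}n_r(X)T^r$ is rational.

To describe $\alpha$, let $Y\subset\AA^n$ be a geometrically irreducible closed subvariety. Choose a resolution $\tY$ of its closure in $\PP^n$ on which the pullback $H$ of the hyperplane at infinity has simple normal crossing support. Let $D=H_{\rm red}$ in the integral case and $D=0$ in the rational case. The (logarithmic) Fujita invariant of $Y$ is
\begin{equation}\label{eq:a}
a(Y)=\min\{a\geq 0\mid K_{\tY}+D+aH \text{ is pseudo-effective}\}.
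\end{equation}
For a hypersurface of degree $d\leq n$ whose closure is smooth and transverse to the hyperplane at infinity, one finds the exponents $n-d$, resp.\ $n+1-d$, familiar from the circle method. The next statement follows from Theorems \ref{main} and \ref{BM}.

\begin{thmblock}
Let $X\subset\AA^n_F$ be a geometrically irreducible closed subvariety.
\begin{enumerate}
\item For every open $U\subset X$ meeting $R^n$, the exponent $\alpha(U)$ is the maximum of $a(Y)$ over the irreducible closed $Y\subset X$ in which $U\cap Y\cap R^n$ is Zariski dense.
\item Assume that $X\cap R^n$ is Zariski dense in $X$, and let $\varepsilon>0$. Then, for every sufficiently small dense open $U\subset X$,
$$
a(X)\leq\alpha(U)\leq a(X)+\varepsilon .
$$
In the rational case one may take $\varepsilon=0$ if $a(X)>0$.
\end{enumerate}
\end{thmblock}

No assumption is made on the singularities of $X$, on its canonical class, or on its reduction at any place. In particular, in the integral case no condition is needed on the boundary at $t=\infty$. Since our height is the standard height on $\PP^n(F)$, the rational case covers projective varieties through their affine charts.

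\subsection{}
The proof has three steps. First, a family of points of height $e$ which is Zariski dense in $Y$ has dimension at most $a(Y)e+\dim Y$. Secondly, suppose that $\tY$ carries a free rational curve of degree $N$ on which $K_\tY+D+a(Y)H$ has degree zero. By gluing such curves to the members of the family we increase the height by at most $N$ and the dimension by at least $a(Y)N$. In the integral case the new points have poles and are not polynomial. We remove the poles by letting them tend to $t=\infty$, in a parameter space chosen so that no dimension is lost in the limit. Thirdly, infinitely many subvarieties $Y$ of unbounded degree may contribute to $n_r(X)$, and periodicity requires a single $N$ for all those with $a(Y)=\alpha$. We obtain it from the determinant method.

\subsection{Results and ideas used}
We use four deep results from birational geometry, each of which is recalled where it is needed. They are the minimal model program of \cite{BCHM}, weak positivity \cite{Fu}, the ascending chain condition for Fujita invariants \cite{DC}, \cite{HL}, and the existence of free rational curves in the smooth locus of a klt Fano variety. The last of these was proved very recently by Xu \cite{Xu}, building on work of Chen and Tseng \cite{CT}.

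Proposition \ref{extremal} is the expected consequence of Xu's theorem, and similar deductions appear in \cite{JLR} and \cite{Wu}. The first step above is a logarithmic variant, with an explicit constant, of the upper bounds in \cite{LT} and \cite{LRT}. Smoothing of combs is due to Koll\'ar, Miyaoka and Mori, see \cite{Ko}, and we impose congruences by blowing up as in \cite{HT}. The determinant computation in Section \ref{sec:5} follows \cite{HB}, \cite{CCL} and \cite{BHV}. The main new ingredients are Lemma \ref{key} and Theorem \ref{period}.

\section{Families of points in subanalytic sets}\label{sec:2}

\subsection{}
For $e\geq0$, let $\bP_e$ be the projective space of nonzero tuples $(q:p)=(q:p_1:\dots:p_n)$ of complex polynomials of degree at most $e$. Writing $x=p_x/q_x$ in lowest terms identifies the set of points of $R^n$ of height exactly $e$ with a locally closed subvariety of $\bP_e$.

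\begin{defn}\label{def:family}
A \emph{family} of height $e$ is an irreducible locally closed subvariety of this variety. For $X\subset K^n$, we denote by $n_r(X)$ the largest dimension of a family of height $<r$ contained in $X$, or $-\infty$ if there is none. For a variety $X$ we put $n_r(X)=n_r(X(K))$.
\end{defn}

For a family $W$, let $Y_W$ be the Zariski closure of the set $W\subset F^n$ in $\AA^n_F$. The generic point of $W$ is a point $x_W\in\CC(W)(t)^n$, and $F(Y_W)=F(x_W)$. Since $F$ is algebraically closed in $\CC(W)(t)$, the variety $Y_W$ is geometrically irreducible. We denote by $v_W$ the restriction to $F(Y_W)$ of the valuation $\ord_t$ of $\CC(W)(t)$.

By a \emph{form} we mean a polynomial $P\in\CC[t][x_0,\dots,x_n]$ which is homogeneous in the $x_i$. We write $v_W(P)$ for the value of $\ord_tP(q_x,p_x)$ at a general point $x$ of $W$. It is the minimum of $\ord_tP(q,p)$ over the closure of $W$ in $\bP_e$.

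\begin{defn}
Two families $W$ and $W'$, possibly of different heights, are \emph{equivalent} if $v_W(P)=v_{W'}(P)$ for every form $P$.
\end{defn}

Equivalent families have the same Zariski closure $Y$ and induce the same valuation on $F(Y)$.

\subsection{}
The following lemma contains all that we need about subanalytic sets. It refines the constructibility result of \cite{BCN}, and is likewise proved by quantifier elimination.

\begin{lem}\label{generic}
Let $X\subset K^n$ be subanalytic, let $W$ be a family and put $Y=Y_W$. Then one of the following holds.
\begin{enumerate}
\item A general point of $W$ lies in the interior of $X\cap Y(K)$ in $Y(K)$, for the $t$-adic topology.
\item A general point of $W$ does not lie in $X$.
\end{enumerate}
Equivalent families fall in the same case.
\end{lem}

\begin{proof}
By \cite[Theorem 4.2]{CLR}, the set $X$ is defined by a Boolean combination of conditions of three kinds: equations $\tau(x)=0$, Presburger conditions on finitely many $\ord\tau(x)$, and constructible conditions on finitely many $\ac\,\tau(x)$. Here the $\tau$ are terms built from the coordinates, constants in $K$, ring operations, inversion (with $0^{-1}=0$) and restricted analytic functions.

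We are free to replace $W$ by a dense open subset. We may thus assume that $W$ is smooth and affine with ring $A$, and that $x_W\in A\llp t\rrp^n$. A point $w\in W(\cO_K)$ defines a continuous $K$-algebra homomorphism
$$
A\llp t\rrp\to K,\qquad g=\sum g_it^i\mapsto g(w)=\sum g_i(w)t^i .
$$
Let $E$ be the closure of $F(Y)$ in $\CC(W)\llp t\rrp$. It is the completion of $F(Y)$ for $v_W$, and it contains $K$. Each term $\tau$ can therefore be evaluated at $x_W$ inside $E$. Call the result $\tau_W$.

We claim that, after shrinking $W$, one has $\tau_W\in A\llp t\rrp$, the leading coefficient of $\tau_W$ is a unit of $A$ unless $\tau_W=0$, and $\tau(x_W(w))=\tau_W(w)$ for all $w\in W(\cO_K)$. The condition on the leading coefficient can always be achieved by shrinking, and the rest follows by induction on $\tau$. Indeed, ring operations pose no problem, and a series with invertible leading coefficient is invertible in $A\llp t\rrp$. If all the arguments of a restricted analytic function lie in $A\llb t\rrb$, its power series converges in $A\llb t\rrb$ and commutes with evaluation at $w$. If one argument has negative order, both sides vanish.

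Consequently, when $\tau_W\neq0$, the order of $\tau(x_W(w))$ is that of $\tau_W$, and its angular component is the leading coefficient of $\tau_W$ evaluated at the reduction of $w$ modulo $t$. After shrinking $W$ once more, the points $x_W(w)$ with $w\in W(\cO_K)$ lie either all in $X$ or all outside $X$. Which of these occurs depends only on the orders of the $\tau_W$ and on the algebraic relations over $\CC$ among their leading coefficients, which are elements of the residue field of $E$. It thus depends only on $Y$ and $v_W$.

Finally, $w\mapsto x_W(w)$ is induced by a dominant rational map $W_K\dashrightarrow Y_K$. This map is smooth at a general complex point of $W$, hence open there by the implicit function theorem. So (1) holds if the points $x_W(w)$ lie in $X$.
\end{proof}

By Noetherian induction, the points of $X\cap R^n$ of given height form a constructible set. Thus Definition \ref{def:family} agrees with the definition in \cite{CCL} for subanalytic sets.

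\section{Fujita invariants and extremal curves}\label{sec:3}

\subsection{}
A nonconstant morphism $\rho:\PP^1\to V$ to a smooth variety is \emph{free} if $\rho^*T_V$ is globally generated. We shall use the following facts from \cite[II.3]{Ko}. A general member of a dominating family of rational curves is free. Conversely, the deformations of a free curve cover a dense open subset of $V$, and a general one avoids any given closed subset of codimension at least two. In particular, pseudo-effective divisors have nonnegative degree on free curves. Recall also that a vector bundle on $\PP^1$ which is generated at one point by its global sections is globally generated, so that its $H^1$ vanishes.

Let $Y\subset\AA^n$ be an irreducible closed subvariety over $\CC$. We call a resolution $\tY$ as in Section \ref{ss:statements} a \emph{good compactification}, and we define $H$, $D$ and $a(Y)$ as there. For a point we put $a(Y)=0$.

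\begin{defn}
Assume that $a(Y)>0$. An \emph{extremal curve of degree $N$} of $Y$ is a free curve $\rho:\PP^1\to\tY$ such that
$$
H\cdot\rho=N\quad\text{and}\quad -(K_\tY+D)\cdot\rho=a(Y)N .
$$
\end{defn}

One has $N>0$ since $H$ is big. Composing with covers of $\PP^1$ gives extremal curves of every degree divisible by $N$.

These notions do not depend on $\tY$. Indeed, if $\mu:\tY'\to\tY$ is a morphism of good compactifications, then $K_{\tY'}+D'-\mu^*(K_\tY+D)$ is effective and exceptional, so both give the same value in (\ref{eq:a}). A general deformation of an extremal curve on $\tY$ lies in the locus over which $\mu$ is an isomorphism, and lifts to an extremal curve. Conversely, the image of a general deformation of an extremal curve on $\tY'$ is free, and $K_\tY+D+a(Y)H$ has nonpositive, hence zero, degree on it.

The definitions make sense over any algebraically closed field of characteristic zero, and are invariant under isomorphisms and extensions of such fields. For $Y$ geometrically irreducible over $F$, we apply them to $Y_{\overline F}$. It is equivalent to apply them to the fiber $Y_c$ at a very general $t=c$.

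\subsection{}
Let $\cA_m$ be the set of all $a(Y)$ with $\dim Y\leq m$, for arbitrary $n$. Since $(\tY,D)$ is log canonical and $H$ is a nef and big Cartier divisor, the following is a special case of \cite[Theorems 1.3 and 1.4]{HL}, which extend results of Di Cerbo.

\begin{thm}[Han-Li]\label{ACC}
The set $\cA_m$ contains no infinite strictly increasing sequence. In the rational case, $\cA_m\cap[\varepsilon,\infty)$ is finite for every $\varepsilon>0$.
\end{thm}

In particular, for every $\alpha>0$ there is $\varepsilon>0$ with
\begin{equation}\label{eq:gap}
\cA_m\cap[\alpha-\varepsilon,\alpha)=\emptyset .
\end{equation}

\begin{thm}[{Xu \cite[Theorem 1.1]{Xu}}]\label{Xu}
The smooth locus of a complex klt Fano variety of positive dimension contains a free rational curve.
\end{thm}

\begin{prop}\label{extremal}
If $a(Y)>0$, then $Y$ has an extremal curve. In particular $a(Y)$ is rational.
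\end{prop}

\begin{proof}
Choose $\eta\in\QQ_{\geq0}$ such that $\Delta=D-\eta H$ is effective with coefficients $<1$. Thus $\eta$ is small and positive in the integral case, and zero in the rational case. Put $b=a(Y)+\eta$. As $H$ is base point free, there is an effective $G\sim_\QQ H$ such that $(\tY,\Delta+bG)$ is klt. The divisor $K_\tY+\Delta+bG\sim_\RR K_\tY+D+a(Y)H$ is pseudo-effective and is not big.

For a klt pair with big boundary, a log terminal model exists if the adjoint divisor is pseudo-effective, and the minimal model program with scaling terminates \cite[Theorem 1.2 and Corollary 1.4.2]{BCHM}. Let $Y_1$ be a log terminal model of $(\tY,\Delta+bG)$. Then $K_{Y_1}+\Delta_1+bG_1$ is nef and is not big. Since $G_1$ is big, $K_{Y_1}+\Delta_1+sG_1$ is not pseudo-effective for $s<b$. Run the program for $K_{Y_1}+\Delta_1+\frac b2G_1$ with scaling of $\frac b2G_1$. Since nef divisors are pseudo-effective, one sees by induction that each step is trivial for $K_{Y_1}+\Delta_1+bG_1$.

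We obtain a birational map $\varphi:\tY\dashrightarrow Y'$, whose inverse contracts no divisor, and a Mori fiber space structure on $Y'$ such that $K_{Y'}+\Delta'+bG'$ is numerically trivial on the fibers. A general fiber is a klt Fano variety. By Theorem \ref{Xu} its smooth locus contains a free curve, which is also free in the smooth locus of $Y'$. The map $\varphi^{-1}$ is an open immersion outside a subset of codimension at least two, and a general deformation of the curve avoids this subset. It is therefore a free curve on $\tY$ on which $K_\tY+\Delta+bG$ has degree zero.
\end{proof}

\section{Enlarging a family}\label{sec:4}

\subsection{}
The main result of this section is the following.

\begin{thm}\label{step}
Let $Y\subset\AA^n_F$ be a geometrically irreducible closed subvariety of dimension $m$, and put $a=a(Y)$.
\begin{enumerate}
\item If $W$ is a family of height $e$ with $Y_W=Y$, then $\dim W\leq ae+m$.
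\item If moreover $Y$ has an extremal curve of degree $N$, there is a family $W'$ equivalent to $W$, of height at most $e+N$, with $\dim W'\geq\dim W+aN$.
\item If $a>0$, there is a dense open $Y^\circ\subset Y$ such that, for every $w\in Y^\circ\cap R^n$ and every $t$-adic neighbourhood $\Omega$ of $w$ in $Y(K)$, one has $n_r(\Omega)\geq ar-O(1)$ as $r\to\infty$.
\end{enumerate}
\end{thm}

We may assume that $m\geq 1$. We shall interpret points of $Y$ as sections of a smooth model, chosen so that a condition at $t=0$ or $t=\infty$ amounts to meeting a given component of the fiber. Conditions of this kind are preserved by deformation.

\subsection{Models}
A \emph{model} of $Y$ is a smooth projective complex variety $\cY$ with morphisms $\pi:\cY\to\PP^n$ and $f:\cY\to\PP^1$, subject to three conditions: $(\pi,f)$ is birational onto the closure of $Y$; the geometric generic fiber of $f$ is a good compactification; and the closure $\cD$ of the divisor $D$ has simple normal crossings. We denote by $\cH$ the pullback under $\pi$ of the hyperplane at infinity.

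A section $\gamma$ of $f$ \emph{represents} $w\in Y(F)$ if $\pi\circ\gamma=w$ and $\gamma$ meets the open set on which $(\pi,f)$ is an embedding. Then $\gamma$ is determined by $w$, and $\cH\cdot\gamma$ is the height of $w$. Put
$$
\chi(\gamma)=m-K_{\cY/\PP^1}\cdot\gamma .
$$
This is the Euler characteristic of the normal bundle of $\gamma$. Every irreducible component of the space of sections through $\gamma$ has dimension at least $\chi(\gamma)$, with equality if $\gamma$ is free \cite[II.1]{Ko}.

A section meets exactly one irreducible component of each fiber. A form $P$ of degree $\delta$ defines a section of $\pi^*\cO(\delta)$ over $f^{-1}(\AA^1)$. If $\gamma$ represents $w$ and meets the component $E_0$ of $f^{-1}(0)$, then
\begin{equation}\label{eq:ord}
\ord_tP(q_w,p_w)\geq\ord_{E_0}P .
\end{equation}
Equality holds if $\gamma(0)$ lies on no other component of the divisor of $P$. Both sides are infinite if $P$ vanishes on $Y$.

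\begin{lem}\label{model}
Let $W$ be a family with $Y_W=Y$. After shrinking $W$, there are a model $\cY$ and a component $E_0$ of $f^{-1}(0)$ with the following properties. Each $w\in W$ is represented by a free section $\gamma_w$ which meets $E_0$ and is disjoint from $\cD$. The map $(w,c)\mapsto\gamma_w(c)$ is dominant. Finally, $\dim W\leq\chi(\gamma_w)$, and $v_W(P)=\ord_{E_0}P$ for every form $P$.
\end{lem}

\begin{proof}
The extension $\CC(W)(t)/F(Y)$ has transcendence degree $\dim W-m$. This bounds the transcendence degree of the corresponding extension of residue fields for $\ord_t$. Hence the residue field of $v_W$ has transcendence degree at least $m$ over $\CC$, so that $v_W$ is a divisorial valuation of $F(Y)/\CC$. The same holds for the restriction to $F(Y)$ of the valuation at $t=\infty$. By \cite[Lemma 2.45]{KM} and resolution of singularities, there is a model on which these two valuations are given by prime divisors $E_0\subset f^{-1}(0)$ and $E_\infty\subset f^{-1}(\infty)$.

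After shrinking $W$, the dominant rational map $W\times\PP^1\dashrightarrow\cY$ is a morphism, and its restrictions $\gamma_w$ are free and represent the points $w$. Thus $\dim W\leq\chi(\gamma_w)$. By construction $W\times\{0\}$ dominates $E_0$, which gives $v_W(P)=\ord_{E_0}P$. Similarly $W\times\{\infty\}$ dominates $E_\infty$, so we may assume that $\gamma_w(\infty)\notin\cD$. In the integral case $\gamma_w(\AA^1)$ does not meet $\cH$, and in the rational case $\cD=0$. Hence $\gamma_w$ is disjoint from $\cD$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}(1)]
Take $\cY$ as in Lemma \ref{model} and a rational number $b>a$. Choose an effective $G\sim_\QQ\cH$ such that $(\cY,\cD+bG)$ is log canonical. For sufficiently divisible $j$, the vector bundle
$$
f_*\cO_\cY\bigl(j(K_{\cY/\PP^1}+\cD+bG)\bigr)
$$
is nonzero, because the divisor is big on the generic fiber. Such direct images are weakly positive for any projective log canonical pair \cite[Theorem 1.1]{Fu}. On $\PP^1$ this means that the bundle is a sum of line bundles of nonnegative degree, so it has a nonzero section. As $\gamma_w$ is free, we get $(K_{\cY/\PP^1}+\cD+b\cH)\cdot\gamma_w\geq0$, that is, $\chi(\gamma_w)\leq be+m$. Let $b$ tend to $a$.
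\end{proof}

\subsection{Moving the poles to infinity}
Suppose that $Y$ has an extremal curve of degree $N$, and let $\cY$ be a model. By a \emph{tooth} we mean a free curve $\rho:\PP^1\to\cY$, contained in a fiber of $f$, such that
$$
\cH\cdot\rho=N\quad\text{and}\quad-(K_\cY+\cD)\cdot\rho=aN .
$$
An extremal curve in a very general fiber is a tooth, and so are its free deformations. Hence there is a dense open $\cU\subset\cY$ through every point of which passes a tooth.

A \emph{comb} is obtained by attaching teeth to a section $\gamma$ at distinct points $\gamma(c_1),\dots,\gamma(c_\ell)$. It is \emph{smoothable} if, as a map from a nodal curve to $\cY$, it is the special member of a flat family of maps over a smooth pointed curve whose other members have source $\PP^1$. By \cite[Theorem II.7.9]{Ko}, every comb becomes smoothable after removing at most $h^1(\gamma^*T_\cY)$ of its teeth.

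\begin{lem}\label{key}
Let $k\subset\CC$ be a countable algebraically closed field over which the model is defined. Let $w\in Y\cap R^n$ be a point of height $e$, represented by a section $\gamma$ which is disjoint from $\cD$ and meets the component $E_0$ of $f^{-1}(0)$. Let $c_1,\dots,c_\ell\in\CC$ be algebraically independent over the field $k(w)$ of definition of the point $w\in\bP_e$. Suppose that some comb with teeth attached at $\gamma(c_1),\dots,\gamma(c_\ell)$ is smoothable.

Then there is a family $W'\subset Y\cap R^n$, of height at most $e+\ell N$, with
$$
\dim W'\geq\chi(\gamma)+a\ell N,
$$
such that, for every form $P$ and every conjugate $w'$ of $w$ under $\operatorname{Aut}(\CC/k)$,
\begin{equation}\label{eq:sandwich}
\ord_{E_0}P\leq v_{W'}(P)\leq\ord_tP(q_{w'},p_{w'}) .
\end{equation}
\end{lem}

\begin{proof}
Put $e'=e+\ell N$. The general member of a smoothing has degree one over $\PP^1$, so it is a section. Let $M$ be an irreducible component of the space of sections containing these members. It is defined over $k$. We replace it by the dense open subset of sections which represent a point of $Y(F)$. Every $\gamma'\in M$ has the numerical class of the comb. The teeth lie in fibers over transcendental points, so $\gamma'$ meets $E_0$, and
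\begin{equation}\label{eq:dimM}
\cH\cdot\gamma'=e',\qquad \dim M\geq\chi(\gamma')=\chi(\gamma)+a\ell N+d,\quad\text{where } d=\cD\cdot\gamma' .
\end{equation}
Sending a section to the point it represents maps $M$ injectively to $\bP_{e'}$. Let $\overline M$ be the closure of the image. By (\ref{eq:ord}), and since divisibility by a given power of $t$ is a closed condition,
\begin{equation}\label{eq:closed}
\ord_tP(q,p)\geq\ord_{E_0}P\quad\text{for all }(q:p)\in\overline M\text{ and all forms }P .
\end{equation}
In particular $p/q\in Y(F)$ whenever $(q:p)\in\overline M$ and $q\neq0$.

We claim that $\overline M$ contains $(q_w:p_w)$, viewed as a point of $\bP_{e'}$. Let $S\to T$ be the smoothing, with special fiber over $o\in T$. The induced morphism $S\to\PP^1\times T$ contracts the teeth and is an isomorphism away from the points $(c_i,o)$. Hence the rational map $\PP^1\times T\dashrightarrow\PP^n$ is defined away from these points. Near $o$ it is given by $n+1$ binary forms of degree $e'$, with coefficients regular on $T$ and not all zero at $o$. These have no common divisorial zero, so their common zeros are points of indeterminacy. Their value at $o$, which is a point of $\overline M$, is therefore
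$$
(uq_w:up_w),\qquad\text{with } u=\prod_{i=1}^\ell(1-t/c_i)^{N_i}\text{ and }\sum_i N_i=\ell N .
$$
The set of $(z_i)\in\CC^\ell$ such that $\prod_i(1-z_it)^{N_i}\cdot(q_w:p_w)$ lies in $\overline M$ is closed and defined over $k(w)$. It contains the generic point $(1/c_i)$, hence also the origin. This proves the claim. Since $\overline M$ is defined over $k$, it contains $(q_{w'}:p_{w'})$ for every conjugate $w'$ as well.

In the rational case $d=0$, and we take for $W'$ a dense open subset of $\overline M$ contained in the image of $M$. The assertions follow from (\ref{eq:dimM}), (\ref{eq:closed}) and the claim.

Consider now the integral case. Let $\cD_j$ be the components of $\cD$, let $h_j$ be their multiplicities in $\cH$, and put $d_j=\cD_j\cdot\gamma'$, so that $\sum d_j=d$. Let $E_\infty$ be the component of $f^{-1}(\infty)$ met by $\gamma$. Since $w$ is polynomial and $\gamma$ avoids $\cD$, the divisor $E_\infty$ has multiplicity $e$ in $\cH$, and $\gamma$ meets no other component of $\cH$. The teeth meet no vertical component of $\cH$. Thus every $\gamma'\in M$ meets $E_\infty$ and avoids the other vertical components of $\cH$. If $\gamma'$ represents $p/q$, in lowest terms, the divisor of $q$ as a binary form of degree $e'$ is therefore
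$$
\gamma'^*\cH=e\cdot\infty+\sum_jh_j\,\gamma'^*\cD_j .
$$
It belongs to the image $Q$ of the morphism
$$
\prod_j\operatorname{Sym}^{d_j}\PP^1\to\operatorname{Sym}^{e'}\PP^1,\qquad(\mathfrak d_j)\mapsto e\cdot\infty+\sum_jh_j\mathfrak d_j ,
$$
and $Q$ is closed of dimension at most $d$. So $(q:p)\mapsto\operatorname{div}q$ defines a morphism
$$
\sigma:\overline M\cap\{q\neq0\}\to Q .
$$
The fiber of $\sigma$ over $e'\cdot\infty$ consists of tuples with constant $q$, that is, of polynomial points of $Y$ of height at most $e'$. By the claim this fiber contains $w$. By the theorem on the dimension of fibers, each of its irreducible components has dimension at least
$$
\dim M-d\geq\chi(\gamma)+a\ell N .
$$
Choose a component through $w$. It is defined over $k$, so it contains all conjugates of $w$. Let $W'$ be its dense open subset on which the height is maximal. Then (\ref{eq:sandwich}) follows from (\ref{eq:closed}) and by specialization to $w'$.
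\end{proof}

\begin{proof}[Proof of Theorem \ref{step}(2)]
Take $\cY$ and $E_0$ as in Lemma \ref{model}, and choose $k$ so that $W$, $\cU$ and the model are defined over $k$. Let $(w,c)$ be a complex point of $W\times\AA^1$ which is generic over $k$. Then $\gamma_w(c)\in\cU$, and we attach a tooth at this point. Since $\gamma_w$ is free, the comb is smoothable. Lemma \ref{key} gives a family $W'$ of height at most $e+N$ and of dimension at least $\chi(\gamma_w)+aN\geq\dim W+aN$.

The conjugates of $w$ are Zariski dense in $W$. For a given form $P$ we may therefore choose $w'$ so that the right hand side of (\ref{eq:sandwich}) equals $v_W(P)$. The left hand side equals $v_W(P)$ by Lemma \ref{model}. Hence $W'$ is equivalent to $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}(3)]
By Proposition \ref{extremal}, $Y$ has an extremal curve of some degree $N$. Fix a model, and let $Y^\circ\subset Y$ be a dense open subset over which $\cY_F$ is isomorphic to $Y$ and contained in $\cU$. A point $w\in Y^\circ\cap R^n$, of height $e$, is represented by a section $\gamma$ which meets $\cU$.

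The section $\gamma$ can meet $\cD$ only at $t=\infty$. Blowing up $\gamma(\infty)$ repeatedly, and replacing $\gamma$ each time by its strict transform, we make it disjoint from $\cD$. Next we blow up $\gamma(0)$ in the same way $J$ times. The linear forms $P_i=q_wx_i-p_{w,i}x_0$ vanish along $\gamma$, so each blow-up increases their order along the component of $f^{-1}(0)$ met by $\gamma$. Hence $\ord_{E_0}P_i\geq J$ for the last exceptional divisor $E_0$. Let $s=\ord_tq_w$ and suppose that $J>s$. If $\ord_tP_i(q_x,p_x)\geq J$ for all $i$, then $\ord_tq_x\leq s$ by coprimality, and so $\ord_t(x_i-w_i)\geq J-2s$. We choose $J$ so large that this forces $x\in\Omega$ for $x\in Y(F)$.

These blow-ups do not affect the other fibers. Choose $k$ so that $w$, $\cU$ and the new model are defined over it, and put $h=h^1(\gamma^*T_\cY)$. For $\ell>h$, attach $\ell$ teeth at points which are algebraically independent over $k$, and remove at most $h$ of them to get a smoothable comb. Lemma \ref{key} gives a family of height at most $e+\ell N$ and of dimension at least $\chi(\gamma)+a(\ell-h)N$. It is contained in $\Omega$ by the first inequality in (\ref{eq:sandwich}). Since $\ell$ is arbitrary, the statement follows.
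\end{proof}

\section{Extremal curves of bounded degree}\label{sec:5}

\subsection{}
In this section $Y$ and $V$ denote irreducible closed subvarieties of a complex affine space. We prove the following uniform version of Proposition \ref{extremal}.

\begin{thm}\label{period}
For every $m$ and every $\alpha>0$ there is an integer $N(m,\alpha)$ such that each $Y$ with $\dim Y\leq m$ and $a(Y)=\alpha$ has an extremal curve of degree $N(m,\alpha)$.
\end{thm}

We first treat varieties of bounded degree. We then show that extremal curves pass from a subvariety in general position to $Y$. Finally, the determinant method provides such a subvariety of bounded degree with almost the same invariant.

\subsection{}
For $x\in R^n$ without pole at $t=0$ we write $\ev(x)=x(0)$.

\begin{lem}\label{bounded}
For all $m$ and $\delta$ there is an integer $N$ such that each $V$ of dimension at most $m$ and degree at most $\delta$, with $a(V)>0$, has an extremal curve of degree $N$.
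\end{lem}

\begin{proof}
Such a $V$ spans an affine subspace of dimension at most $m+\delta$. So, up to affine coordinate changes, these varieties are the fibers $V_s$ of finitely many algebraic families over irreducible bases $T$. We are free to replace a degree by a multiple. By Noetherian induction it thus suffices to treat a dense open subset of $T$, and we may replace $T$ by a variety dominating it. We may then assume that there is a smooth projective family of good compactifications.

Let $a$ be the invariant of the geometric generic fiber. Pseudo-effectivity is preserved under specialization, so $a(V_s)\leq a$ for all $s$, and we may assume that $a>0$. After replacing $T$ again, an extremal curve of the geometric generic fiber extends to a family of free curves in all fibers, with constant intersection numbers. The existence of these curves shows that $a(V_s)\geq a$, and they are extremal.
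\end{proof}

\begin{lem}\label{through}
Suppose that $V$ has an extremal curve of degree $e$. Then, for general $y\in V$, there is a family contained in $V(R)$, of height at most $e$ and dimension at least $a(V)e$, on which $\ev$ is constant with value $y$.
\end{lem}

\begin{proof}
The constant points $V(\CC)$ form a family of height $0$. By Theorem \ref{step}(2) there is an equivalent family $W$ of height at most $e$ and of dimension at least $\dim V+a(V)e$. By equivalence, $v_W(P)=0$ for every form $P$ with complex coefficients which does not vanish on $V$. Thus a general member of $W$ has no pole at $0$, and $\ev$ maps $W$ dominantly to $V$. Take a component of a general fiber.
\end{proof}

\begin{lem}\label{transfer}
For every $Y$ and every $N\geq1$ there is a proper closed subset $Z_N\subset Y$ with the following property. If $V\subset Y$ is not contained in $Z_N$ and has an extremal curve of degree $N$, then $a(V)\leq a(Y)$. If equality holds, then $Y$ has an extremal curve of degree $N$.
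\end{lem}

\begin{proof}
Put $m=\dim Y$. The points of $Y(R)$ of height at most $N$ without pole at $0$ form a finite union of families $M$. Choose $Z_N$ so that it contains $\ev(M)$ whenever $\ev:M\to Y$ is not dominant, and so that otherwise the fibers of this map over $Y\setminus Z_N$ have dimension at most $\dim M-m$.

Let $V$ be as in the statement. Applying Lemma \ref{through} at a general point of $V\setminus Z_N$, we find one of the families $M$ such that $\ev:M\to Y$ is dominant and $\dim M\geq a(V)N+m$. Dominance implies that $Y_M=Y_F$. Indeed, a nonzero element of $\CC[Y][t]$ vanishing on $M$ could be divided by a power of $t$ and reduced modulo $t$, to give a nonzero function vanishing on $\ev(M)$. Theorem \ref{step}(1) now yields $a(V)\leq a(Y)$.

In case of equality, $M$ has height exactly $N$. After shrinking, $M$ is smooth and its members lift to a dominant morphism $M\times\PP^1\to\tY$. Let $\rho$ be the free curve corresponding to a general $x\in M$. The inverse image of $D$ is contained in $M\times\{\infty\}$, so a local equation of a component of $D$ pulls back to a unit times a power of $1/t$. Differentiation along $M$ therefore embeds $T_xM$ in $H^0(\rho^*T_\tY(-\log D))$. These sections generate the fiber at $t=0$, since $\ev$ is smooth at $x$. Hence the bundle is globally generated, and
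$$
a(Y)N+m\leq\dim M\leq m-(K_\tY+D)\cdot\rho .
$$
Thus the pseudo-effective divisor $K_\tY+D+a(Y)H$ has nonpositive degree on the free curve $\rho$, and $\rho$ is extremal.
\end{proof}

\subsection{The determinant method}

\begin{prop}\label{det}
For every $m$ and every $\varepsilon>0$ there is an integer $\delta(m,\varepsilon)$ with the following property. Let $Y$ have dimension at most $m$, and let $Z\subset Y$ be a proper closed subset. Then there is $V\subset Y$, not contained in $Z$, with
$$
\deg V\leq\delta(m,\varepsilon)\quad\text{and}\quad a(V)\geq a(Y)-\varepsilon .
$$
\end{prop}

\begin{proof}
We argue by induction on $m$. If $a(Y)=0$ we take a point for $V$. So suppose that $\dim Y=m\geq1$ and $a=a(Y)>0$. For a positive integer $\delta$ put
$$
\mu=\binom{\delta+m+1}{m+1},\qquad s=\lfloor(\mu/2)^{1/m}\rfloor .
$$
Since $\delta/s\to0$ as $\delta\to\infty$, we can fix $\delta$, in terms of $m$ and $\varepsilon$, with $2m\delta/s\leq\varepsilon/4$. If $\deg Y\leq\delta$ we take $V=Y$. Otherwise it suffices, by induction, to find $V_1\subset Y$ of dimension $<m$, not contained in $Z$, with $a(V_1)\geq a-\varepsilon/2$.

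A general linear projection maps $Y$ birationally onto a hypersurface of degree $\deg Y>\delta$ in $\AA^{m+1}$. Hence there are complex polynomials $P_1,\dots,P_\mu$ of degree at most $\delta$ which are linearly independent on $Y$. By Proposition \ref{extremal}, $Y$ has an extremal curve of some degree $e\geq4m/\varepsilon$. Let $W$ be the family given by Lemma \ref{through} at a general smooth point $y\in Y\setminus Z$, and put $J=\lfloor2\delta e/s\rfloor+1$.

Choose local coordinates $z=(z_1,\dots,z_m)$ on $Y$ at $y$. The class modulo $t^J$ of a point of $W$ is determined by that of its local coordinates, so it depends on at most $m(J-1)$ parameters. Hence $W$ contains a family $W_1$, all of whose members are congruent modulo $t^J$, with
\begin{equation}\label{eq:W1}
\dim W_1\geq ae-m(J-1)\geq(a-\varepsilon/4)e .
\end{equation}
For $w_1,\dots,w_\mu\in W_1$, consider $\Delta=\det(P_i(w_j))$. Write $z(w_j)=z(w_1)+t^Ju_j$ with $u_j\in\cO_K^m$. Each $P_i$ is a formal power series in $z$ with complex coefficients, so
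$$
P_i(w_j)=\sum_{\beta}b_{i\beta}\,t^{J|\beta|}u_j^\beta\qquad\text{with }b_{i\beta}\in\cO_K .
$$
In the resulting expansion of $\Delta$, only sets of $\mu$ distinct multi-indices $\beta$ contribute. At most $s^m\leq\mu/2$ multi-indices satisfy $|\beta|<s$. Therefore
$$
\ord_t\Delta\geq Js\mu/2>\mu\delta e .
$$
On the other hand, $\Delta\prod_jq_{w_j}^\delta$ is a polynomial of degree at most $\mu\delta e$. Thus $\Delta=0$.

Since this holds for all choices of the $w_j$, some nontrivial $F$-linear combination of the $P_i$ vanishes on $W_1$. It does not vanish on $Y_F$, so $Y_{W_1}$ has dimension $<m$. By (\ref{eq:W1}) and Theorem \ref{step}(1),
$$
a(Y_{W_1})\geq a-\varepsilon/4-m/e\geq a-\varepsilon/2 .
$$
Fix $w\in W_1$, and let $V_1\subset Y$ be the fiber of $Y_{W_1}$ at a very general $t=c$. It has the same dimension and the same invariant as $Y_{W_1}$. It contains $w(c)$, which is not in $Z$ because $w(0)=y\notin Z$.
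\end{proof}

\begin{proof}[Proof of Theorem \ref{period}]
Choose $\varepsilon<\alpha$ satisfying (\ref{eq:gap}), and let $N$ be given by Lemma \ref{bounded} for $m$ and $\delta(m,\varepsilon)$. Given $Y$, apply Proposition \ref{det} with $Z=Z_N$. The resulting $V$ satisfies $a(V)\geq\alpha-\varepsilon$, hence $a(V)\geq\alpha$ by (\ref{eq:gap}), and it has an extremal curve of degree $N$. By Lemma \ref{transfer}, $a(V)=\alpha$ and $Y$ has an extremal curve of degree $N$.
\end{proof}

The same argument gives a logarithmic version of the closedness theorem of Hacon and Jiang \cite{HJ}.

\begin{cor}\label{closed}
For every $Y$ and every $\varepsilon>0$, the subvarieties $Y'\subset Y$ with $a(Y')>a(Y)+\varepsilon$ are all contained in one proper closed subset of $Y$.
\end{cor}

\begin{proof}
Let $m=\dim Y$, and let $N$ be given by Lemma \ref{bounded} for $m$ and $\delta(m,\varepsilon)$. Suppose that such a $Y'$ is not contained in $Z_N$. Proposition \ref{det}, applied to $Y'$ and $Y'\cap Z_N$, gives $V\not\subset Z_N$ of degree at most $\delta(m,\varepsilon)$ with $a(V)>a(Y)$. This $V$ has an extremal curve of degree $N$, contradicting Lemma \ref{transfer}.
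\end{proof}

\section{A geometric analogue of the Batyrev-Manin conjecture}\label{sec:6}

\subsection{}
We can now determine $n_r(X)$ for an arbitrary subanalytic set.

\begin{defn}
Let $X\subset K^n$ be subanalytic. An irreducible closed subvariety $Y\subset\AA^n_F$ is \emph{admissible} for $X$ if the points of $R^n$ lying in the interior of $X\cap Y(K)$ in $Y(K)$ are Zariski dense in $Y$.
\end{defn}

An admissible $Y$ is geometrically irreducible, since it has a dense set of $F$-points. It satisfies $\dim Y\leq\dim X$, since $X$ contains a neighbourhood in $Y(K)$ of a smooth point. If $X$ is the set of $K$-points of a locally closed subvariety, then $Y$ is admissible exactly when $X\cap Y\cap R^n$ is Zariski dense in $Y$, because in that case $X\cap Y(K)$ is Zariski open in $Y(K)$.

\begin{thm}\label{main}
Let $X\subset K^n$ be a subanalytic set of dimension $m$ which meets $R^n$. Then
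$$
\alpha=\alpha(X)=\max\{a(Y)\mid Y\text{ admissible for }X\}
$$
exists and is rational. One has $n_r(X)\leq\alpha(r-1)+m$ for every $r\geq1$, and
$$
n_{r+N}(X)=n_r(X)+\alpha N
$$
for all large $r$, where $N=N(m,\alpha)$ if $\alpha>0$ and $N=1$ if $\alpha=0$.
\end{thm}

\begin{proof}
Every point of $X\cap R^n$ is admissible. So the maximum exists by Theorem \ref{ACC}, and it is rational by Proposition \ref{extremal}. If $W\subset X$ is a family, then $Y_W$ is admissible by Lemma \ref{generic}. If $W$ has height $<r$, Theorem \ref{step}(1) gives
\begin{equation}\label{eq:upper}
\dim W\leq a(Y_W)(r-1)+m\leq\alpha(r-1)+m .
\end{equation}
This proves the upper bound. If $\alpha=0$, the sequence $n_r(X)$ is nondecreasing and bounded, hence eventually constant.

Suppose that $\alpha>0$. By Theorem \ref{step}(3), applied to an admissible $Y$ with $a(Y)=\alpha$, there is a constant $C$ such that $n_r(X)\geq\alpha r-C$ for large $r$. Let $W\subset X$ be a family of height $<r$ and of dimension $n_r(X)$. By (\ref{eq:upper}),
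$$
\alpha-\frac{C+m}{r-1}\leq a(Y_W)\leq\alpha .
$$
For large $r$ this forces $a(Y_W)=\alpha$, by (\ref{eq:gap}). By Theorem \ref{period}, $Y_W$ then has an extremal curve of degree $N$. Theorem \ref{step}(2) gives a family equivalent to $W$, of height $<r+N$ and of dimension at least $n_r(X)+\alpha N$. A dense open subset of it lies in $X$ by Lemma \ref{generic}. Hence
$$
n_{r+N}(X)\geq n_r(X)+\alpha N\quad\text{for all large }r .
$$
On each residue class modulo $N$, the sequence $n_r(X)-\alpha r$ is thus eventually nondecreasing. It is bounded above and takes its values in the discrete set $\ZZ+\alpha\ZZ$, so it is eventually constant.
\end{proof}

\subsection{}
For algebraic varieties we obtain the exponent predicted by Batyrev and Manin.

\begin{thm}\label{BM}
Let $X\subset\AA^n_F$ be a geometrically irreducible closed subvariety of dimension $m$.
\begin{enumerate}
\item For every $\varepsilon>0$ there is a dense open $U\subset X$ such that
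$$
n_r(U)\leq(a(X)+\varepsilon)(r-1)+m\quad\text{for all }r\geq1 .
$$
In the rational case, if $a(X)>0$, this also holds for $\varepsilon=0$.
\item If $X\cap R^n$ is Zariski dense in $X$, then $n_r(U)\geq a(X)r-O(1)$ for every dense open $U\subset X$.
\end{enumerate}
\end{thm}

\begin{proof}
The field $\overline F$ is isomorphic to $\CC$, so Corollary \ref{closed} applies to $X_{\overline F}$. Let $U$ be the complement of the Galois conjugates of the resulting closed subset. Every family $W$ contained in $U$ satisfies $a(Y_W)\leq a(X)+\varepsilon$, and (1) follows from Theorem \ref{step}(1). In the rational case with $a(X)>0$, Theorem \ref{ACC} allows us to choose $\varepsilon$ so that $\cA_m$ does not meet $(a(X),a(X)+\varepsilon]$, and then $a(Y_W)\leq a(X)$. Under the hypothesis of (2), $X$ is admissible for $U(K)$, and Theorem \ref{main} applies.
\end{proof}

\subsection{From $\PP^1$ to other curves}
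Because Theorem \ref{main} allows congruence conditions, it yields a nonlinear counterpart of the Riemann-Roch theorem on any curve.

\begin{cor}
Let $B$ be a smooth projective connected complex curve, let $\mathfrak d$ be a nonzero effective divisor on $B$, and let $X\subset\AA^n$ be a locally closed subvariety over $\CC(B)$. Let $d_r$ be the dimension of the set of points of $X$ with coordinates in $H^0(B,\cO(r\mathfrak d))$, and suppose that this set is nonempty for some $r$. Then there are $\alpha\in\QQ_{\geq0}$ and $N\geq1$ such that $d_{r+N}=d_r+\alpha N$ for all large $r$.
\end{cor}

\begin{proof}
Choose $s\geq1$ and a function $t\in\CC(B)$ with polar divisor $s\mathfrak d$. Fix $j\in\{0,\dots,s-1\}$ and write $t_*\cO(j\mathfrak d)=\bigoplus_i\cO(e_i)$. This gives a basis $(\omega_i)$ of $\CC(B)$ over $\CC(t)$ such that $H^0(B,\cO((j+rs)\mathfrak d))$ consists of the sums $\sum z_i\omega_i$ with $z_i\in\CC[t]$ of degree at most $r+e_i$. Put $e=\max e_i$ and $z_i'=t^{e-e_i}z_i$. The conditions on $z_i$ say that $z_i'$ is a polynomial of degree at most $r+e$ with $\ord_tz_i'\geq e-e_i$. We make this substitution in each of the $n$ coordinates. Membership in $X$ becomes a constructible condition over $F$. Hence $d_{j+rs}=n_{r+e+1}(X_j)$, in the integral case, for some subanalytic set $X_j$. Apply Theorem \ref{main} to each $X_j$. The slopes agree because $d_r$ is nondecreasing.
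\end{proof}

\begin{remark}
Two natural strengthenings of Theorem \ref{main} fail in the integral case. First, the number of irreducible components obeys no such law. Indeed, by \cite{BCN} there are analytic curves on which the number of polynomial points of degree $<r$ is finite and grows arbitrarily fast. Secondly, no algorithm computes $\alpha(X)$ from equations for $X$ with coefficients in $\ZZ[t]$. Indeed, the disjoint union of $X\times\AA^1$ and a constant point has positive exponent if and only if $X(\CC[t])\neq\emptyset$, and this condition is undecidable by a theorem of Denef \cite{De78}.
\end{remark}

The proof of Lemma \ref{key} uses that the boundary is either empty or the support of a hyperplane section. This leaves the following case open.

\begin{question}
Does Theorem \ref{main} extend to integral points on quasi-projective varieties which are neither affine nor projective?
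\end{question}

\end{document}
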